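# A subquadratic exponent in the fewnomial bound and in Khovanskii's Bézout theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ real polynomials in $n$ variables with $n+k+1$ monomials in total have at most $2^{O(k^2/\log k)}n^k$ nondegenerate positive solutions. The previous general bound, due to Bihan and Sottile, is of order $2^{k(k-1)/2}n^k$, and its quadratic exponent goes back to Khovanskii's work of 1980. We also replace the factor $2^{k(k-1)/2}$ in Khovanskii's Bézout theorem for arbitrary Pfaffian chains of length $k$ by $2^{O(k^2\log\log k/\log k)}$. We give applications to vertically parametrized systems, Gaussian mixtures and the VC dimension of sigmoid networks.

## 1. Introduction

The generic number of complex solutions of a vertically parametrized system $C(u\star x^B)=0$ is now well understood [8, 11], and Checa [7] characterizes the parameters for which it is attained. The motivating application, steady states of reaction networks, concerns *positive* solutions [15]. Every sparse real system is a specialization of a vertical system, so bounding positive solutions uniformly is the classical fewnomial problem.

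For $n,k\ge1$, consider systems of $n$ equations, each a real linear combination of the same $n+k+1$ monomials $\xi^a$ with $a\in\mathbb R^n$. Let $\Xi_{n,k}$ be the largest possible number of nondegenerate solutions in $\mathbb R^n_{>0}$. A solution is *nondegenerate* if the Jacobian determinant does not vanish there. Logarithms are natural.

### Previous results

Khovanskii [12, 13] proved $\Xi_{n,k}\le 2^{\binom{n+k}{2}}(n+1)^{n+k}$. Bihan and Sottile [6] improved this to
$$
\Xi_{n,k}<\frac{e^2+3}{4}\,2^{\binom k2}\,n^k. \tag{1}
$$
The order $n^k$ is correct for fixed $k$ [5], and it was recently shown that $\Xi_{n,k}\ge\binom{n+k}{n}$ [16]. That paper records (1) as the best known upper bound. For other recent work on upper bounds, including sign rules and small cases, see [4, 17].

The factor $2^{\binom k2}$ comes from Khovanskii's general method. A *Pfaffian chain* of length $k$ and degree $\alpha\ge1$ on $\mathbb R^n$ is a sequence of smooth functions $f_1,\dots,f_k$ with
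$$
df_j=\sum_{i=1}^n P_{ij}(\xi,f_1,\dots,f_j)\,d\xi_i,
$$
where the $P_{ij}$ are polynomials of degree at most $\alpha$. Let $P_1,\dots,P_n$ be polynomials with $\deg P_i\le\beta_i$ and $\beta_i\ge1$. Khovanskii's Bézout theorem [13] says that the system $P_i(\xi,f_1(\xi),\dots,f_k(\xi))=0$ has at most
$$
2^{\binom k2}\,\beta_1\cdots\beta_n\Big(\sum_i\beta_i-n+\min(n,k)\alpha+1\Big)^k \tag{2}
$$
nondegenerate solutions. The exponents of $\alpha$ and of the $\beta_i$ are sharp [3]. The sharpness of the dependence on $k$ is left open in [3]. To my knowledge, no bound with exponent $o(k^2)$ was known in either (1) or (2).

### New results

**Theorem 1.** For all $n,k\ge1$ we have $\Xi_{n,k}\le A(k)\,n^k$, where $A(k)$ depends only on $k$ and
$$
\log A(k)\le\Big(\frac{\pi}{\sqrt6}+o(1)\Big)\frac{k^2}{\log k}\qquad(k\to\infty).
$$
Explicitly, for every real $q\ge2$,
$$
\Xi_{n,k}\le\Big(\frac q{q-1}\Big)^{\binom k2}\Big(16k^2\,(q+1)^{\exp(\pi q\sqrt{2/3})}\Big)^k\,n^k. \tag{3}
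$$

**Theorem 2.** In Khovanskii's bound (2), the factor $2^{\binom k2}$ can be replaced by a number $A^*(k)$ depending only on $k$, with
$$
\log A^*(k)\le\Big(\frac12+o(1)\Big)\frac{k^2\log\log k}{\log k}.
$$

So in both bounds the optimal factor is smaller than $2^{\varepsilon k^2}$ for every $\varepsilon>0$ and all large $k$. Nothing is lost in the other parameters. The improvement is asymptotic, and (1) and (2) remain better for small $k$. We do not settle whether a singly exponential bound holds.

### Method

Khovanskii uses Rolle's theorem to replace the $k$ transcendental equations, one at a time, by Jacobian equations. The degree doubles at each step, and Bézout's theorem then gives $2^{\binom k2}$.

We use a variant of his argument in which each new equation has the form $h_{j+1}=\text{const}$, with $h_{j+1}$ a derivative of $h_j$. The derivatives of $h_{j+1}$ are universal expressions in those of $h_j$. These expressions are homogeneous, apart from a shift by one order of differentiation. The shift causes a large relative growth of degree only for derivatives of low order.

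We make these few derivatives into new unknowns of reduced weight. Each has a bounded cost in the weighted Bézout inequality, and the growth per step falls from $2$ to $q/(q-1)$. For fewnomials the new unknowns are indexed by partitions of integers below $q^2$, which lets us take $q$ of order $\log k$.

The Rolle argument is essentially Khovanskii's, and trading degree for extra unknowns is familiar from algebraic complexity [2]. The new ingredient is the count in Section 5.

## 2. The main estimate

Let $r\ge0$, $k\ge1$ and $m=r+k$. We are given:

- polynomials $P_1,\dots,P_r\in\mathbb R[x_1,\dots,x_m]$ with $\deg P_i\le\beta_i$ and $\beta_i\ge1$;
- a real polynomial $Q$ and real polynomial $1$-forms $\eta_1,\dots,\eta_k$, where $Q$ and the coefficients of the $\eta_j$ have degree at most $\delta$, with $\delta\ge1$;
- a union $U$ of connected components of $\{Q\ne0\}\subset\mathbb R^m$, and smooth functions $\psi_1,\dots,\psi_k$ on $U$.

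We assume one of two hypotheses.

**(T)** For each $j$, $Q\,d\psi_j=\eta_j$ at every point of $U$ where $\psi_j=\dots=\psi_k=0$.

**(C)** For each $j$, $Q\,d\psi_j=\eta_j$ at every point of $U$.

Put
$$
D=\sum_{i=1}^r(\beta_i-1)+k\delta .
$$
Let $N$ be the number of nondegenerate solutions in $U$ of
$$
P_1=\dots=P_r=\psi_1=\dots=\psi_k=0. \tag{4}
$$

**Theorem 3.** Let $q\ge2$ and $b\ge0$ be real, and put $T=q+b$ and $\lambda=q/(q-1)$. In case (T), let $E$ be the number of nonempty finite sequences $(a_1,\dots,a_\ell)$ of positive integers with
$$
\sum_{s=1}^{\ell}(a_s+b)<qT .
$$
In case (C), let $E$ be the number of such sequences up to reordering. Then
$$
N\le\beta_1\cdots\beta_r\,(8D)^k\,\lambda^{\binom k2}\,(T+1)^{kE}.
$$

Sections 3–5 prove this theorem. We may assume $N>0$.

## 3. A frame and a sequence of derivatives

Let $M(x)$ be the $m\times m$ matrix whose rows are the coefficients of $dP_1,\dots,dP_r,\eta_1,\dots,\eta_k$. Let $J=\det M$, so $\deg J\le D$. Define
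$$
X_{\mathbb C}=\{(x,w)\in\mathbb C^{m+1}: P_1=\dots=P_r=0,\ wQJ=1\},\qquad X=X_{\mathbb C}\cap(U\times\mathbb R).
$$
The defining equations have independent differentials on $X_{\mathbb C}$, which is therefore smooth of dimension $k$. The set $X$ is open and closed in the real locus of $X_{\mathbb C}$. Hence it is a $k$-dimensional submanifold of $\mathbb R^{m+1}$ and a closed subset of it. Put
$$
\Gamma_j=\{p\in X:\psi_j(p)=\dots=\psi_k(p)=0\},\qquad \Gamma_{k+1}=X.
$$
A solution of (4) is nondegenerate exactly when $J\neq0$ there. Thus $N=|\Gamma_1|$.

For $1\le i\le k$, let $v_i$ be the vector field in the $x$-directions with coefficient vector $wQ^2\operatorname{adj}(M)e_{r+i}$, and set
$$
V_i=v_i-w^2\,v_i(QJ)\,\frac{\partial}{\partial w}.
$$
On $X_{\mathbb C}$ we have $Mv_i=Qe_{r+i}$ and $V_i(wQJ)=0$. So the polynomial vector fields $V_1,\dots,V_k$ are tangent to $X_{\mathbb C}$, and they form the frame dual to $\eta_1/Q,\dots,\eta_k/Q$. Under either hypothesis,
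$$
V_i\psi_j=\begin{cases}1&i=j\\0&i\ne j\end{cases}\qquad\text{at every point of }\Gamma_j. \tag{5}
$$
In case (C), the rational forms $\eta_j/Q$ are closed on $U$, hence wherever they are defined. A frame dual to closed forms commutes. So in case (C) the $V_i$ commute on $X_{\mathbb C}$.

From now on $\deg$ means weighted degree, where each $x_i$ has weight $1$ and $w$ has weight $D$. The entries of $\operatorname{adj}(M)e_{r+i}$ have degree at most $D-\delta$. Hence the coefficients of $v_i$ have degree at most $2D+\delta\le3D$. Also $\deg(QJ)\le2D$, so $\deg(w^2v_i(QJ))\le7D$. It follows that $V_i$ raises degrees by at most $6D$. Put
$$
h_1=x_1^2+\dots+x_m^2+w^2.
$$
Then $\deg h_1=2D$, and
$$
\deg(V_{i_1}\cdots V_{i_\ell}h_1)\le 8D\ell\qquad(\ell\ge1). \tag{6}
$$

Set $O_0=O_1=X_{\mathbb C}$ and $\partial_{1,i}=V_i$. For $j=1,\dots,k$, define recursively
$$
h_{j+1}=\partial_{j,j}h_j\ \text{ on }O_j,\qquad O_{j+1}=\{p\in O_j:h_{j+1}(p)\ne0\},
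$$
$$
\partial_{j+1,i}=\partial_{j,i}-\frac{\partial_{j,i}h_j}{h_{j+1}}\,\partial_{j,j}\ \text{ on }O_{j+1}\qquad(j<i\le k). \tag{7}
$$
Thus $h_j$ is regular on $O_{j-1}$ and $\partial_{j,i}$ is regular on $O_j$. All these objects are defined over $\mathbb R$.

**Lemma 4.** For $1\le j\le i\le k$, the following hold on $O_j$.

(a) $\partial_{j,i}h_l=0$ for $l<j$.

(b) At each point, $\partial_{j,i}-V_i$ lies in the span of $V_1,\dots,V_{j-1}$.

(c) In case (C), the fields $\partial_{j,j},\dots,\partial_{j,k}$ commute.

*Proof.* Parts (a) and (b) follow from (7) by induction on $j$. Part (c) holds for $j=1$. If it holds for $j$, then by (7) the bracket $[\partial_{j+1,i},\partial_{j+1,i'}]$ has the form $\varphi\,\partial_{j,j}$. By (a) this bracket annihilates $h_j$. So $\varphi h_{j+1}=0$, and $\varphi=0$ on $O_{j+1}$. ∎

For $c=(c_1,\dots,c_k)\in(\mathbb R\setminus\{0\})^k$, consider the complex fibre
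$$
F(c)=\{p\in O_k:h_1(p)=c_1,\dots,h_k(p)=c_k\}.
$$
By (a), the matrix $(\partial_{j,j}h_l)_{1\le j,l\le k}$ is triangular with diagonal $h_2,\dots,h_{k+1}$. Hence every point of $F(c)\cap O_{k+1}$ is isolated in $F(c)$.

## 4. The Rolle step

**Proposition 5.** For every nonempty finite $S\subset\Gamma_1$ there is $c\in(\mathbb R\setminus\{0\})^k$ such that $F(c)$ has at least $|S|$ isolated points.

*Proof.* We choose nonzero numbers $c_1,c_2,\dots$ successively, and put
$$
Y_0=X,\qquad Y_j=\{p\in Y_{j-1}:h_j(p)=c_j\}.
$$
For any such choice, induction gives $Y_j\subset O_j$, so $h_{j+1}$ is continuous on $Y_j$. The set $Y_1$ is compact because $h_1$ is proper on $X$. Therefore $Y_j$ is compact for every $j\ge1$.

We construct finite sets
$$
S_j\subset Y_j\cap\Gamma_{j+1}\cap O_{j+1},\qquad |S_j|\ge|S|,
$$
starting with $S_0=S$. The set $S_k\subset F(c)\cap O_{k+1}$ then proves the proposition.

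Suppose $S_{j-1}$ has been constructed, and let
$$
\mathcal C=Y_{j-1}\cap\Gamma_{j+1}\cap O_j\ \supset S_{j-1}.
$$
Inside $X\cap O_j$, this set is defined by the $k-1$ equations $h_l=c_l$ for $l<j$ and $\psi_l=0$ for $l>j$. Apply to these functions the vectors
$$
\partial_{1,1},\dots,\partial_{j-1,j-1},V_{j+1},\dots,V_k.
$$
By Lemma 4 and (5), the resulting matrix at a point of $\mathcal C$ is block triangular. One diagonal block is triangular with diagonal $h_2,\dots,h_j$, and the other is the identity. So $\mathcal C$ is a smooth $1$-manifold.

Again by Lemma 4 and (5), the field $\partial_{j,j}$ is tangent to $\mathcal C$ and nowhere zero. Moreover $\partial_{j,j}\psi_j=1$ at every zero of $\psi_j$ on $\mathcal C$. Orient $\mathcal C$ by this field. Then $\psi_j$ crosses each of its zeros from negative to positive. Consequently each component contains at most one zero, and a circle contains none. The points $p\in S_{j-1}$ are zeros of $\psi_j$, so they lie on distinct components $\mathcal C_p\cong\mathbb R$.

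Suppose $j=1$. Then $\mathcal C$ is closed in $\mathbb R^{m+1}$, so $h_1\to\infty$ at both ends of each $\mathcal C_p$. By Sard's theorem, choose a regular value $c_1>\max_{S_0}h_1$ of $h_1|_{\mathcal C}$. It is attained at least twice on each $\mathcal C_p$.

Suppose $j\ge2$. Then $h_j$ does not vanish on $\mathcal C$. For each $\varepsilon>0$, the set
$$
\mathcal C\cap\{|h_j|\ge\varepsilon\}=Y_{j-1}\cap\Gamma_{j+1}\cap\{|h_j|\ge\varepsilon\}
$$
is compact. So $h_j$ has constant sign on $\mathcal C_p$ and tends to $0$ at both ends. Pick a sign that occurs for at least half of the points $p$. Choose a regular value $c_j$ of $h_j|_{\mathcal C}$ with that sign and with $0<|c_j|<\min_{S_{j-1}}|h_j|$. It is attained at least twice on each of the corresponding components.

In both cases we obtain at least $|S_{j-1}|$ points of $\mathcal C\cap\{h_j=c_j\}$. Since $c_j$ is a regular value, $h_{j+1}=\partial_{j,j}h_j$ is nonzero at these points. They form $S_j$. ∎

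## 5. Counting the fibre

### 5.1. Two lemmas

The first lemma is the classical weighted Bézout inequality.

**Lemma 6.** Give $z_1,\dots,z_s$ positive real weights $\mu_1,\dots,\mu_s$. Let $g_1,\dots,g_s$ be polynomials of weighted degrees at most $d_1,\dots,d_s$, with all $d_i>0$. Their zero set in $\mathbb C^s$ has at most $\prod d_i/\prod\mu_i$ isolated points.

*Proof.* Decreasing the weights preserves the hypothesis. By continuity we may therefore assume they are rational, and by scaling that they are integers.

There are finitely many isolated zeros. After a translation, which does not raise weighted degrees, none of them has a zero coordinate. Substitute $z_i=\zeta_i^{\mu_i}$. Each isolated zero gives $\prod\mu_i$ isolated zeros of a system with ordinary degrees at most $d_i$. By Bézout's inequality [9, Example 12.3.1], that system has at most $\prod d_i$ isolated zeros. ∎

A *word of level $j$* is a sequence $I=(i_1,\dots,i_\ell)$ with letters in $\{j,\dots,k\}$. Put
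$$
h_{j,I}=\partial_{j,i_1}\cdots\partial_{j,i_\ell}h_j .
$$
This function is regular on $O_j$, and $h_{j,(j)}=h_{j+1}$. In case (C), it does not depend on the order of the letters.

**Lemma 7.** Let $j<k$ and let $I$ be a word of level $j+1$. On $O_{j+1}$, the function $h_{j+1,I}$ is an integer linear combination of products
$$
h_{j+1}^{-e}\;h_{j,I_0}h_{j,I_1}\cdots h_{j,I_e}\qquad(e\ge0). \tag{8}
$$
Here $I_0,\dots,I_e$ are nonempty words of level $j$. Their letters, taken together with multiplicity, are the letters of $I$ and $e+1$ additional copies of $j$.

*Proof.* Call such a product a *term of type $I$*. In this definition we allow $I$ to be any word of level $j$. We use induction on the length of $I$. For the empty word, $h_{j+1}=h_{j,(j)}$ is a term with $e=0$.

For $i\ge j$, the derivation $\partial_{j,i}$ takes a term of type $I$ to an integer combination of terms of type $iI$. Indeed, differentiating a factor $h_{j,I_\nu}$ adds the letter $i$. Differentiating $h_{j+1}^{-e}$ gives $-e\,h_{j+1}^{-e-1}h_{j,(i,j)}$, which adds the letters $i,j$ and increases $e$ by one.

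Next, multiplication by $h_{j+1}^{-1}h_{j,(i)}$ takes a term of type $jI$ to a term of type $iI$. By (7),
$$
\partial_{j+1,i}=\partial_{j,i}-h_{j+1}^{-1}h_{j,(i)}\,\partial_{j,j}.
$$
So $\partial_{j+1,i}$ also takes terms of type $I$ to integer combinations of terms of type $iI$. ∎

From now on all words are nonempty. In case (C) we identify words that differ by reordering, and fix one representative of each class. Fix one expansion (8) for each $j$ and $I$.

### 5.2. The weights

For $0\le j\le i\le k$ define
$$
\omega_j(i)=8D\,\lambda^j\,(T+i-j),
$$
and for a word put $\omega_j(I)=\sum_s\omega_j(i_s)$. Since $\lambda^{-1}=1-1/q$ and $T=q+b$, for $1\le j\le i$ we have
$$
\omega_j(i)-\omega_{j-1}(i)=8D\,\lambda^j\,\frac{(i-j+1)+b}{q}>0. \tag{9}
$$

Call a word $I$ of level $j$ *light* if
$$
\sum_s\big((i_s-j+1)+b\big)<qT,
$$
and *heavy* otherwise. There are at most $E$ light words of each level, and $(j)$ is one of them. Summing (9) over the letters, and using $\omega_j(j)=8D\lambda^jT$, gives
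$$
\omega_{j-1}(I)\le\omega_j(I)-\omega_j(j)\qquad\text{for heavy }I. \tag{10}
$$
Every word $I\ne(j)$ of level $j$ has a letter larger than $j$ or has at least two letters. So $\omega_j(I)\ge\frac{T+1}{T}\,\omega_j(j)$, which gives
$$
0<\omega_j(I)\le(T+1)\big(\omega_j(I)-\omega_j(j)\big)\qquad\text{for }I\ne(j). \tag{11}
$$

### 5.3. The enlarged system

Fix $c\in(\mathbb R\setminus\{0\})^k$. For $1\le j<k$ and each light word $I\ne(j)$ of level $j$, introduce a new unknown
$$
\theta_{j,I}\quad\text{of weight}\quad\omega_j(I)-\omega_j(j)>0.
$$
For $1\le j<k$ and each word $I$ of level $j$, we define polynomials $R_{j,I}$ and $G_{j,I}$ in $(x,w,\theta)$ recursively.

- Put $R_{1,I}=V_{i_1}\cdots V_{i_\ell}h_1$.
- Given the $R_{j,I}$, put
$$
G_{j,I}=\begin{cases}
c_{j+1}&\text{if }I=(j),\\
\theta_{j,I}&\text{if }I\ne(j)\text{ is light},\\
R_{j,I}&\text{if }I\text{ is heavy}.
\end{cases}
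$$
- Obtain $R_{j+1,I}$ from the expansion (8) of $h_{j+1,I}$ by replacing $h_{j+1}^{-e}$ with the constant $c_{j+1}^{-e}$, and each $h_{j,I_\nu}$ with $G_{j,I_\nu}$.

**Lemma 8.** We have $\deg R_{j,I}\le\omega_{j-1}(I)$ and $\deg G_{j,I}\le\omega_j(I)-\omega_j(j)$.

*Proof.* The bound on $R_{1,I}$ follows from (6), since $\omega_0(i)\ge8D$.

Assume the bound on $R_{j,I}$ for all $I$. The bound on $G_{j,I}$ holds by definition for light words, and by (10) for heavy words. Each product in $R_{j+1,I}$ then has degree at most
$$
\sum_{\nu=0}^{e}\big(\omega_j(I_\nu)-\omega_j(j)\big)
=\omega_j(I)+(e+1)\omega_j(j)-(e+1)\omega_j(j)=\omega_j(I),
$$
by the count of letters in Lemma 7. ∎

Now consider the system
$$
\begin{gathered}
P_1=\dots=P_r=0,\qquad wQJ=1,\qquad h_1=c_1,\\
R_{j,I}=G_{j,I}\qquad(1\le j<k,\ I\text{ light of level }j).
\end{gathered} \tag{12}
$$
It has one equation for each unknown $\theta_{j,I}$, and $r+2+(k-1)=m+1$ further equations. So it is square.

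**Lemma 9.** Projection to the coordinates $(x,w)$ maps the complex solutions of (12) bijectively onto $F(c)$.

*Proof.* Let $(p,\theta)$ be a solution. Then $p\in O_1$ and $h_1(p)=c_1$. We show by induction on $j<k$ that $p\in O_j$ and that $R_{j,I}(p,\theta)=h_{j,I}(p)$ for all words $I$ of level $j$.

For $j=1$ this holds because the $V_i$ are tangent to $X_{\mathbb C}$. Assume it for $j$. Then $G_{j,I}(p,\theta)=h_{j,I}(p)$ for all $I$, by (12) for light words and by definition for heavy words. In particular,
$$
\theta_{j,I}=h_{j,I}(p)\quad\text{for light }I\ne(j),\qquad h_{j+1}(p)=c_{j+1}\ne0 .
$$
Hence $p\in O_{j+1}$. If $j+1<k$, the expansion (8) gives the assertion for $j+1$. We conclude that $p\in F(c)$ and that $p$ determines $\theta$.

Conversely, let $p\in F(c)$ and put $\theta_{j,I}=h_{j,I}(p)$. We have $h_{j,(j)}(p)=c_{j+1}$ for $j<k$. The same induction gives $R_{j,I}(p,\theta)=G_{j,I}(p,\theta)=h_{j,I}(p)$ for all $j<k$ and all $I$. So $(p,\theta)$ solves (12). ∎

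*Proof of Theorem 3.* The bijection in Lemma 9 is continuous. Hence each isolated point of $F(c)$ comes from an isolated solution of (12). We apply Lemma 6 to (12) and group the factors as follows.

- The equations $P_i=0$ and the unknowns $x$ contribute at most $\beta_1\cdots\beta_r$.
- The equation $wQJ=1$ and the unknown $w$ contribute at most $3D/D=3$.
- The equation $h_1=c_1$ contributes $2D$.
- The equation $R_{j,(j)}=c_{j+1}$ contributes at most $\omega_{j-1}(j)=8D\lambda^{j-1}(T+1)$.
- For light $I\ne(j)$, the equation $R_{j,I}=\theta_{j,I}$ has degree at most $\omega_j(I)$, by Lemma 8 and (9). Together with the unknown $\theta_{j,I}$, it contributes at most $T+1$, by (11).

So the number of isolated points of $F(c)$ is at most
$$
\beta_1\cdots\beta_r\cdot 6D\cdot\prod_{j=1}^{k-1}\Big(8D\,\lambda^{j-1}(T+1)^E\Big)
\le\beta_1\cdots\beta_r\,(8D)^k\lambda^{\binom k2}(T+1)^{kE}.
$$
By Proposition 5, the same bound holds for the size of every finite subset of $\Gamma_1$. It therefore holds for $N$. ∎

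## 6. Proofs of Theorems 1 and 2

**Corollary 10.** In the setting of Section 2, $N\le K(k)\,\beta_1\cdots\beta_r\,D^k$, where $K(k)$ depends only on $k$ and on the case, and
$$
\log K(k)\le
\begin{cases}
\big(\frac{\pi}{\sqrt6}+o(1)\big)\,k^2/\log k&\text{in case (C)},\\[2pt]
\big(\frac12+o(1)\big)\,k^2\log\log k/\log k&\text{in case (T)}.
\end{cases}
$$

*Proof.* In case (C) take $b=0$. Then $E$ is the number of partitions of positive integers smaller than $q^2$. We use the classical generating function estimate. For $t>0$,
$$
\log E\le tq^2-\sum_{a\ge1}\log(1-e^{-ta})
=tq^2+\sum_{s\ge1}\frac1{s(e^{ts}-1)}\le tq^2+\frac{\pi^2}{6t}.
$$
Taking $t=\pi/(q\sqrt6)$ gives
$$
E\le\exp\big(\pi q\sqrt{2/3}\big). \tag{13}
$$

In case (T) take $b=q\log(2q)$. Then
$$
\sum_{a\ge1}e^{-(a+b)/q}=\frac1{2q(e^{1/q}-1)}\le\frac12 .
$$
Each sequence counted by $E$ satisfies $\prod_s e^{-(a_s+b)/q}>e^{-T}$. Summing over all nonempty sequences gives $Ee^{-T}\le\sum_{\ell\ge1}2^{-\ell}=1$. Thus
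$$
E\le e^T=(2eq)^q. \tag{14}
$$

For large $k$, choose $q$ so that the right side of (13), respectively (14), equals $k/(\log k)^3$. Then
$$
q\sim\frac{\log k}{\pi\sqrt{2/3}}\ \text{ in case (C)},\qquad q\sim\frac{\log k}{\log\log k}\ \text{ in case (T)}.
$$
In both cases $T=O(\log k)$, so $kE\log(T+1)=o(k^2/\log k)$. Finally,
$$
\binom k2\log\lambda\le\frac{k^2}{2(q-1)}.
$$
Theorem 3 now gives the claim. For the finitely many remaining $k$, take $q=2$. ∎

*Proof of Theorem 1.* Divide the equations by one of the monomials, and put $m=n+k$. The system becomes
$$
P_i(\xi^{a_1},\dots,\xi^{a_m})=0\qquad(1\le i\le n),
$$
with each $P_i$ of degree at most $1$. If the $a_l$ do not span $\mathbb R^n$, every solution is degenerate. Otherwise, let $\gamma_1,\dots,\gamma_k\in\mathbb R^m$ be a basis of the linear relations among the $a_l$. On $U=\mathbb R^m_{>0}$ put
$$
\psi_j=\sum_{l=1}^m\gamma_{jl}\log x_l .
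$$
The $d\psi_j$ are everywhere independent, and $\xi\mapsto(\xi^{a_1},\dots,\xi^{a_m})$ is a diffeomorphism from $\mathbb R^n_{>0}$ onto $\{\psi_1=\dots=\psi_k=0\}$. So the nondegenerate positive solutions correspond to the nondegenerate solutions of (4).

Hypothesis (C) holds with $Q=x_1\cdots x_m$, $\eta_j=Q\,d\psi_j$, $\delta=m$ and $\beta_i=1$. Thus
$$
D=k(n+k)\le2k^2n.
$$
Theorem 3 with $b=0$, together with (13), gives (3). Corollary 10 gives the first assertion, with $A(k)=(2k^2)^kK(k)$. ∎

For example, $q=3$ and $b=0$ give $E=66$. Hence $\Xi_{n,k}\le(3/2)^{\binom k2}(4^{68}k^2n)^k$.

*Proof of Theorem 2.* Use coordinates $(\xi,y)$ on $U=\mathbb R^{n+k}$. Put $Q=1$, $\delta=\alpha$, and
$$
\psi_{k+1-j}=y_j-f_j(\xi),\qquad
\eta_{k+1-j}=dy_j-\sum_iP_{ij}(\xi,y_1,\dots,y_j)\,d\xi_i .
$$
Where $\psi_{k+1-j}=\dots=\psi_k=0$, we have $y_l=f_l(\xi)$ for all $l\le j$. So (T) holds.

The $d\psi_j$ are independent, and the common zero set of the $\psi_j$ is the graph of the chain. Hence the nondegenerate solutions of the Pfaffian system correspond to those of (4), with the polynomials $P_i(\xi,y)$. Moreover,
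$$
D=\sum_i\beta_i-n+k\alpha\le k\Big(\sum_i\beta_i-n+\min(n,k)\alpha+1\Big).
$$
Apply Corollary 10 and take $A^*(k)=k^kK(k)$. ∎

## 7. Applications

### Vertical systems and steady states

**Corollary 11.** Consider a system $C(u\star x^B)=0$, $Lx=c$ of $n$ equations in $n$ unknowns, with $m$ parameters $u$ and real matrices $B,C,L$. For all real $u$ and $c$, it has at most $A(m)\,n^m$ nondegenerate positive solutions.

*Proof.* The system involves only $1$, the variables $x_1,\dots,x_n$, and the $m$ monomials $x^B$. Apply Theorem 1. ∎

In particular, take a reaction network with $n$ species, $m$ reactions and mass-action or power-law kinetics. It has at most $2^{O(m^2/\log m)}n^m$ nondegenerate positive steady states in each stoichiometric class.

### Gaussian mixtures

Améndola, Engström and Haase [1] bounded the number of nondegenerate critical points of a mixture of $k$ Gaussians on $\mathbb R^n$ by $2^{n+\binom k2}(5+3n)^k$. Nguyen [14] refined this by using $k-1$ exponentials in place of $k$.

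**Corollary 12.** A mixture of $k$ Gaussians on $\mathbb R^n$ has at most $2^{n+O(k^2/\log k)}n^k$ nondegenerate critical points.

*Proof.* Write the density as $\sum_je^{g_j(\xi)}$ with quadratic polynomials $g_j$. On $\mathbb R^n\times\mathbb R^k_{>0}$, take
$$
P_i=\sum_jy_j\,\frac{\partial g_j}{\partial\xi_i},\qquad \psi_j=\log y_j-g_j(\xi),\qquad Q=y_1\cdots y_k.
$$
Hypothesis (C) holds with $\beta_i=2$ and $\delta=k+1$. So $D=n+k(k+1)\le3k^2n$, and Corollary 10 applies. ∎

### Sigmoid networks

Consider a feedforward network with $s$ units and $W$ real parameters $\tau$. Each unit outputs $\sigma(g)$, where $\sigma(t)=1/(1+e^{-t})$. Here $g$ is an affine function of the inputs and of earlier outputs, whose coefficients are parameters. An input is accepted if the last output exceeds $1/2$. Karpinski and Macintyre [10] proved that the VC dimension is $O(s^2W^2)$.

**Corollary 13.** For $sW\ge2$, the VC dimension is $O\big(s^2W^2/\log(sW)\big)$.

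*Proof.* We count sign patterns, as in [10]. Suppose $v$ inputs are shattered, and let $F_i(\tau)$ be the last output on the $i$-th of them. For thresholds $t_i$ slightly larger than $1/2$, all $2^v$ strict sign patterns of $(F_i-t_i)_i$ occur.

By Sard's theorem, choose the $t_i$ so that each set $Z_S=\{F_i=t_i\text{ for }i\in S\}$ is cut out by equations with independent differentials. Then $Z_S$ is empty for $|S|>W$. Choose $\tau_0$ so that $|\tau-\tau_0|^2$ is a Morse function on every $Z_S$.

For each sign pattern, take a point nearest to $\tau_0$ in the closure of the set realizing it. Let $S$ be the set of indices with $F_i=t_i$ at that point. The closure contains a neighbourhood of the point in $Z_S$, so the point is critical on $Z_S$. Each point arises from at most $2^W$ patterns.

For $S=\emptyset$ there is one critical point. For $S\neq\emptyset$, the critical points correspond to nondegenerate solutions $(\tau,\mu)$ of
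$$
\tau-\tau_0=\sum_{i\in S}\mu_i\nabla F_i(\tau),\qquad F_i(\tau)=t_i\quad(i\in S).
$$
Introduce an unknown $y\in(0,1)$ for the output of each unit on each input in $S$, with the equation $\log\frac y{1-y}-g=0$. There are $k\le sW$ such unknowns, and each $g$ has degree at most $2$ in $(\tau,y)$. So (C) holds with $Q=\prod y(1-y)$ and $\delta=2k+1$.

Since $\sigma'=\sigma(1-\sigma)$, the chain rule turns the displayed system into at most $2W$ polynomial equations of degree at most $3s+1$. By Corollary 10, each $Z_S$ has at most $H$ critical points, where $\log H=O(s^2W^2/\log(sW))$.

There are at most $(v+1)^W$ sets $S$ with $|S|\le W$. Therefore $2^v\le2^W(v+1)^WH$, which gives $v=O(W\log(2W)+\log H)$. ∎
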